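\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}
\title{Universal hard edge of random matrix models with additional two-body interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random matrix models with an additional two-body interaction can be solved by biorthogonal polynomials, but only in the unitary class, and their large $N$ behavior is known only for special interactions and regular potentials. We determine the hard edge limit, where the additional interaction can change the local statistics, for a general class of interactions and any strength of level repulsion. The limit exists and depends only on the leading exponents of the model at the origin. The potential need only be continuous, with a sharp H\"older condition at the origin, and the spectrum may consist of any number of bands. The proof uses monotonicity and scale invariance in place of polynomials.\\
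PACS Nos. 05.40, 02.10.Yn, 72.10.Bg.
\end{abstract}
\newpage

Random matrix theory accounts for much of the transport in disordered conductors \cite{Beenakker}, but the transmission eigenvalues of a metallic wire do not interact through a pure logarithm. Their joint probability distribution (jpd) contains a second product of differences, taken in a nonlinear function of the eigenvalues \cite{BR,Caselle}. Muttalib \cite{Muttalib} showed that a jpd with the interaction $\prod_{i<j}[r(x_i)-r(x_j)][s(x_i)-s(x_j)]$, where $r$ and $s$ are polynomials, has determinantal correlations built from biorthogonal polynomials. For $r=x$, $s=x^k$ and a linear potential these polynomials are explicit. Later work showed where the additional interaction matters. In the bulk of the spectrum the standard statistics survive in the cases that have been analyzed \cite{GV,WY}. At the hard edge $x=0$, Borodin \cite{Borodin} found a new limit for each $s=x^\theta$, $\theta\neq1$. Its independence of the potential was proved by Riemann--Hilbert methods, first for integer $\theta$ or $1/\theta$ \cite{KM} and then by Wang \cite{Wang} for real $\theta$. Wang's theorem for the correlation kernel requires the pure power interaction and a real analytic potential with $xV''+V'>0$, so that the spectrum is a single band. Outside the unitary class, the hard edge has been treated for the standard interaction $|x_i-x_j|^\beta$. The limit was constructed by Ram\'{\i}rez and Rider \cite{RR}, and it was shown to be universal for $\beta\geq1$ and polynomial $V$ with $V(x^2)$ uniformly convex \cite{RW}. A characterization of that limit by loop equations, parallel to those in the bulk and at the soft edge, has been announced \cite{Loop}. For additional interactions with general exponents the level density has been studied \cite{Yadav}, but to our knowledge even the existence of a hard edge limit has been open.

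In this work we construct that limit and prove its universality. The result covers every pair of polynomials with positive derivatives on $(0,\infty)$, the interaction of the wire without approximation, and all positive exponents. It also removes the analyticity and single band assumptions from the unitary case.

We consider $N$ levels $0<x_1<\dots<x_N$ with the jpd
\begin{equation}\label{jpd}
P_N(x)\propto\prod_{i<j}\prod_{l=1}^m|s_l(x_i)-s_l(x_j)|^{\beta_l}\;\prod_i x_i^\alpha e^{-NV(x_i)-V_1(x_i)},
\end{equation}
where $\beta_l>0$ and $\alpha>-1$. The models of \cite{Muttalib} have $m=2$ and $\beta_1=\beta_2=1$. We assume that $s_l(0)=0$ and
\begin{equation}\label{sl}
s_l'(x)=x^{\theta_l-1}e^{\rho_l(x)},\qquad \rho_l'(x)=O(x^{\delta_0-1})\quad(x\to0),
\end{equation}
with $\theta_l>0$, $\delta_0>0$ and $\rho_l\in C^1(0,\infty)$. Put $\beta=\sum\beta_l$, $\gamma=\sum\beta_l\theta_l$ and $\nu=\min\theta_l$. The function
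\begin{equation}\label{chi}
\chi(z)=\sum_l\beta_l\cot(\pi z/\theta_l)
\end{equation}
decreases from $+\infty$ to $-\infty$ on $(0,\nu)$, and we call its zero $\kappa$. The functions $V$ and $V_1$ are continuous on $[0,\infty)$. At infinity we assume $V/\ln(2+x+\sum s_l)\to\infty$ and $V_1/V\to0$. At the origin we assume
\begin{equation}\label{holder}
|V(x)-V(0)|+|V_1(x)-V_1(0)|=O(x^p)\quad\mbox{for some }p>\kappa .
\end{equation}
The limiting level distribution $\mu$ is the probability measure which minimizes
\begin{equation}\label{energy}
I(\mu)=\iint A\,d\mu\,d\mu,\qquad A(x,y)=V(x)+V(y)-\sum_l\beta_l\ln|s_l(x)-s_l(y)| .
\end{equation}

Near the origin the interaction approaches, up to a constant, the scale invariant form
$$w(x,y)=\prod_l|x^{\theta_l}-y^{\theta_l}|^{\beta_l}.$$
Let $y=(y_j)_{j>M}$ be fixed points of $(0,\infty]$ with $0<\sum y_j^{-\nu}<\infty$. We write $G_M(\cdot|y)$ for the law of $M$ levels $0<x_1<\dots<x_M<\min y_j$ with density proportional to
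\begin{equation}\label{gibbs}
\prod_{i<j\leq M}w(x_i,x_j)\;\prod_{i\leq M}\Big[x_i^\alpha\prod_{j>M}w(x_i/y_j,1)\Big].
\end{equation}
We will prove the following three statements.

\medskip
\noindent(i) {\em There is a random sequence $0<\xi_1<\xi_2<\dots$, unique in law, such that $\xi_j/j^{1/\kappa}\to1$ almost surely and, for every $M$, the law of its first $M$ terms given the others is $G_M(\cdot|(\xi_j)_{j>M})$. It depends only on $\alpha$ and the pairs $(\theta_l,\beta_l)$. Almost surely $\xi_j=j^{1/\kappa}[1+O(j^{-1/4})]$.}

\medskip
\noindent(ii) {\em The limit $c=\lim_{x\to0}x^{-\kappa}\mu[0,x]$ exists and is finite. It is positive whenever $V$ attains its global minimum at the origin.}

\medskip
\noindent(iii) {\em Suppose $c>0$ and put $X_j=(cN)^{1/\kappa}x_j$. For every $k$, the law of $(X_1,\dots,X_k)$ converges in total variation to that of $(\xi_1,\dots,\xi_k)$ as $N\to\infty$. The $k$-point correlation function of the $X_j$ converges to that of the $\xi_j$ in $L^1([0,S]^k)$ for every $S$.}
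\medskip

Several ingredients of the proof come from earlier work. Freezing distant levels and comparing the others with a reference measure is an idea of Bourgade, Erd\H{o}s and Yau \cite{BEY}. Descriptions by conditional laws, as in (i), have been developed for the bulk process and for the unitary Bessel process \cite{DLR}. For the standard ensembles, the convexity and the lattice inequality used below are noted in \cite{BKM}. The existence proof in (ii) is modeled on the Tauberian treatment of entire functions with real zeros \cite{PW}. The new point is that monotonicity and scale invariance together prevent a relative error in the distant levels from growing as one approaches the origin.

We begin with the scale invariant model (\ref{gibbs}). Constants $C,c_1,c_2,\dots$ are positive and depend only on the model, and $C$ may change from line to line. In the variables $u_i=\ln x_i$, with $u_j=\ln y_j$ for $j>M$, the density is proportional to $e^{-H}$, where
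\begin{equation}\label{ham}
H(u)=-\sum_{i\leq M}[\alpha+1+\gamma(i-1)]u_i+\sum_{i\leq M}\sum_{j>i}\phi(u_j-u_i).
\end{equation}
Here $\phi(u)=-\sum_l\beta_l\ln(1-e^{-\theta_lu})$ for $u>0$, and $\phi(u)=\infty$ for $u\leq0$. On $(0,\infty)$ both $\phi$ and $\phi''=\sum_l\beta_l\theta_l^2/[4\sinh^2(\theta_lu/2)]$ are positive and decreasing. In particular $H$ is convex. Also $\phi(u)\leq Ce^{-\nu u}$ for $u\geq1$.

Write $P\preceq P'$ if every bounded increasing function of the levels has mean under $P$ at most its mean under $P'$. The Holley--Preston inequality \cite{Holley} says that this holds if the densities satisfy $P(u\wedge u')P'(u\vee u')\geq P(u)P'(u')$, where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum. The two numbers $u_j\vee u_j'-u_i\vee u_i'$ and $u_j\wedge u_j'-u_i\wedge u_i'$ lie between $u_j-u_i$ and $u_j'-u_i'$ and have the same sum. Convexity of $\phi$ therefore verifies the condition term by term, and we get
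\begin{equation}\label{mono}
G_M(\cdot|y)\preceq G_M(\cdot|y')\qquad\mbox{if $y_j\leq y_j'$ for all $j$.}
\end{equation}
For the same reason, (\ref{mono}) remains true if its right side is weighted by $\prod_i\psi(x_i)$, with $\psi\geq0$ nondecreasing, and normalized. Now put
$$\ell_j=j^{1/\kappa},\qquad v_j=u_j-\ln\ell_j,\qquad Q_M=G_M(\cdot|(\ell_j)_{j>M}).$$
Multiplying all $y_j$ by a constant multiplies all levels by the same constant. Hence
\begin{equation}\label{sandwich}
e^{-\epsilon}Q_M\preceq G_M(\cdot|y)\preceq e^{\epsilon}Q_M\qquad\mbox{if $|v_j|\leq\epsilon$ for all $j>M$,}
\end{equation}
where $e^{\pm\epsilon}Q_M$ denotes the law of the levels of $Q_M$ multiplied by $e^{\pm\epsilon}$.

We next show that the upper half of the levels of $Q_M$ stay close to the $\ell_j$. Precisely, for $M\geq2$ and $0<t\leq1$,
\begin{equation}\label{conc}
Q_M\Big(\max_{M/2<j\leq M}|v_j|\geq t\Big)\leq\exp(-c_1t^3M^2+CM\ln M).
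\end{equation}
The reason is that the configuration $u^*_j=\ln\ell_j$ is nearly in equilibrium. Indeed
$$b_i\equiv\frac{\partial H}{\partial u_i}(u^*)=-(\alpha+1)-\sum_{j\geq1,\,j\neq i}F(j/i),\qquad F(s)=\sum_l\frac{\beta_l\theta_l}{1-s^{\theta_l/\kappa}},$$
and the principal value of $\int_0^\infty F\,ds$ is $\pi\kappa\chi(\kappa)=0$. Subtract from $F$ the function equal to $\beta\kappa/(1-s)$ on $(0,2)$ and to zero elsewhere. By symmetry about $s=1$ this changes neither the sum nor the integral. What remains is integrable and of bounded variation, so its sum over the points $j/i$ differs from $i$ times its integral by a bounded amount. Thus $|b_i+\alpha+1|\leq C_0$, with $C_0$ independent of $i$, $M$ and $\alpha$.

Suppose first that $\alpha\geq C_0$, so that $-C\leq b_i\leq0$. We have
\begin{equation}\label{taylor}
H(u)-H(u^*)=\sum_{i\leq M}b_iv_i+\sum_{i\leq M}\sum_{j>i}D_{ij}(v_j-v_i),
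\end{equation}
where $D_{ij}(s)=\phi(d_{ij}+s)-\phi(d_{ij})-s\phi'(d_{ij})\geq0$ and $d_{ij}=\kappa^{-1}\ln(j/i)$. Since $v_i\leq\kappa^{-1}\ln(M+1)$, the first sum is at least $-CM\ln M$. Let $M/3\leq k\leq M$. If $v_k\geq t$, the ordering of the levels gives $v_i\geq t/2$ for $k\leq i\leq ke^{\kappa t/2}$, and all these $i$ are at most $M$ because $v_{M+1}=0$. If $v_k\leq-t$, it gives $v_i\leq-t/2$ for $ke^{-\kappa t/2}\leq i\leq k$. In either case at least $c_2tM$ indices $i\in[c_2M,M]$ have $|v_i|\geq t/2$. Pair each of them with each $j\in(2M,3M]$. For such a pair $v_j=0$ and $d_{ij}\leq C$, so $D_{ij}\geq\phi''(C+1)t^2/8$. Therefore
\begin{equation}\label{cost}
H(u)-H(u^*)\geq c_3t^3M^2-CM\ln M\qquad\mbox{if }\max_{M/3\leq k\leq M}|v_k|\geq t.
\end{equation}
On the other hand, a standard argument for log-concave densities \cite{KMil} gives
$$e^{-H(u^*)/2}\int e^{-H(u)/2}du\leq\int e^{-H((u+u^*)/2)}du=2^M\int e^{-H(u)}du .$$
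So the mean of $e^{[H(u)-H(u^*)]/2}$ is at most $2^M$. Markov's inequality and (\ref{cost}) prove (\ref{conc}), even with the maximum taken over $M/3\leq j\leq M$.

For general $\alpha$ choose a positive integer $i_0$ with $\alpha'=\alpha+i_0\gamma\geq C_0$, and let $Q'_M$ be the measure with exponent $\alpha'$. The weighted form of (\ref{mono}) gives $Q_M\preceq Q_M'$, which bounds upward deviations. For downward deviations, condition on $x_1,\dots,x_{i_0}$. The other $M-i_0$ levels then follow (\ref{gibbs}) with exponent $\alpha'$, fixed points $y_j=\ell_{j+i_0}\geq\ell_j$, and the nondecreasing weight $\psi(x)=\exp[-\sum_{i\leq i_0}\phi(\ln(x/x_i))]$. They therefore dominate $Q'_{M-i_0}$. For large $M$ and $j>M/2$ we have $j-i_0\geq(M-i_0)/3$ and $\ln(\ell_j/\ell_{j-i_0})\leq C/M$. Thus for $t\geq2C/M$ the previous case applies with $t/2$ in place of $t$. For smaller $t$, or bounded $M$, (\ref{conc}) is trivial once its constant $C$ is enlarged. This proves (\ref{conc}).

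We now iterate this estimate, halving the number of free levels at each step. We allow a perturbation $W$, which will later contain everything that is not scale invariant. Fix $\sigma>0$, and let $n\leq K$ be powers of two. Let $X_1,\dots,X_K$ have a law proportional to $e^{-W}G_K(\cdot|y)$, put $X_j=y_j$ for $j>K$, and write $v_j=\ln(X_j/\ell_j)$. Assume that $|v_j|\leq\epsilon$ for $j>K$. Assume also that for each power of two $M\leq K$, whenever $|v_j|\leq1$ for all $j>M$, the oscillation of $W$ as a function of $X_1,\dots,X_M$ is at most
\begin{equation}\label{omega}
\omega_M=\eta M^2(M/K)^\sigma .
\end{equation}
Put $t_M=M^{-1/4}+[\omega_M/(c_1M^2)]^{1/3}$, and let $\epsilon_M$ be $\epsilon$ plus the sum of $t_{M'}$ over the powers of two $M'\in(M,K]$. Summing two geometric series gives
\begin{equation}\label{epsn}
\epsilon_n\leq\epsilon+C(n^{-1/4}+\eta^{1/3}),
\end{equation}
and we suppose that the right side is at most $1$.

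Let $n<M\leq K$, and condition on levels $X_j$, $j>M$, which satisfy $|v_j|\leq\epsilon_M$. The law of the first $M$ levels then has a density between $e^{-\omega_M}$ and $e^{\omega_M}$ with respect to $G_M(\cdot|(X_j)_{j>M})$. By (\ref{sandwich}) and (\ref{conc}), the probability that $|v_j|>\epsilon_M+t_M=\epsilon_{M/2}$ for some $j\in(M/2,M]$ is at most
$$2\exp(\omega_M-c_1t_M^3M^2+CM\ln M)\leq2\exp(-c_1M^{5/4}+CM\ln M)\leq Ce^{-M}.$$
Taking $M=K,K/2,\dots,2n$ in turn, we obtain
\begin{equation}\label{rigid}
\mbox{Prob}\,(|v_j|\leq\epsilon_n\mbox{ for all }j>n)\geq1-Ce^{-n}.
\end{equation}
For $k\leq n$ let $\Phi(z)$ be the probability that $\ln X_i>z_i$ for all $i\leq k$, and let $\Phi_n(z)$ be the same probability under $Q_n$. Conditioning on the levels $j>n$ and using (\ref{sandwich}) once more gives
\begin{equation}\label{compare}
e^{-\omega_n}\Phi_n(z+\epsilon_n)-Ce^{-n}\leq\Phi(z)\leq e^{\omega_n}\Phi_n(z-\epsilon_n)+Ce^{-n},
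\end{equation}
where the shifts act on every coordinate of $z$. The constants do not depend on $K$.

Statement (i) follows by taking $W=0$, $y=\ell$ and $\epsilon=\eta=0$. Then (\ref{compare}) says that the laws of $(\ln X_1,\dots,\ln X_k)$ under $Q_n$ and $Q_K$ are within L\'evy distance $Cn^{-1/4}$. This distance is complete and metrizes weak convergence on $\mathbb R^k$. The laws therefore converge as $K\to\infty$ through powers of two. The limits are consistent in $k$ and define a sequence $\xi$. The bound (\ref{rigid}) passes to the limit with $\epsilon_n=Cn^{-1/4}$, and the Borel--Cantelli lemma gives $\xi_j=\ell_j[1+O(j^{-1/4})]$.

To find the conditional laws of $\xi$, we use the distance $\sum_j|y_j^{-\nu}-y_j'^{-\nu}|$ between sequences. The factor $\exp[-\sum_j\phi(\ln(y_j/x))]$ is at most $1$, vanishes for $x\geq\min y_j$, and is continuous in $y$ when $x\neq\min y_j$. By dominated convergence, $y\mapsto G_k(\cdot|y)$ is continuous in total variation. By (\ref{rigid}) the tails $\sum_{j>n}X_j^{-\nu}$ are uniformly small in probability, so $X$ converges to $\xi$ in law for this distance as well. For bounded continuous $f$ and $g$ we may thus pass to the limit in the identity
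$$E\big[f(X_1,\dots,X_k)\,g((X_j)_{j>k})\big]=E\Big[g((X_j)_{j>k})\int f\,dG_k(\cdot|(X_j)_{j>k})\Big].$$
So $\xi$ has the required conditional laws, and in particular it is strictly increasing. If $\xi'$ is another sequence as in (i), the probability that $|\ln(\xi_j'/\ell_j)|\leq\epsilon$ for all $j>K$ tends to $1$. Applying (\ref{sandwich}) with $M=K$, and letting $K\to\infty$ and then $\epsilon\to0$, shows that $\xi'$ has the law of $\xi$. This proves (i).

We turn to the general jpd (\ref{jpd}) and write
$$\sum_l\beta_l\ln|s_l(x)-s_l(y)|=\ln w(x,y)+h(x,y).$$
By (\ref{sl}), the derivative of $s_l$ with respect to $x^{\theta_l}$ is positive and continuous on $[0,\infty)$, and near the origin it equals a constant times $1+O(x^{\delta_0})$. So $h$ is continuous on $[0,\infty)^2$. Fix $0<\tau<\min(\kappa,\nu-\kappa,p-\kappa,\delta_0/2)$. There is an $x_0\in(0,1)$ such that
\begin{equation}\label{hbound}
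|h(x,y)-h(0,y)|\leq Cx^{\kappa+\tau}\big[1+\max(x,y)^{\tau-\kappa}\big]\qquad(0<x\leq x_0,\ y\geq0).
\end{equation}
Indeed, for $y\leq2x$ the left side is $O(x^{\delta_0})$. For $y>2x$ its $l$th term is $\beta_l$ times $\ln[1-s_l(x)/s_l(y)]-\ln[1-(x/y)^{\theta_l}]$. This is $O((x/y)^{\theta_l}y^{\delta_0})$ when $y$ is below a small constant, and $O(x^{\theta_l})$ otherwise. Each of these bounds implies (\ref{hbound}).

We need the standard facts about $\mu$ \cite{LDP}, and recall why they hold here. The kernel $A$ is bounded below, continuous with values in $(-\infty,\infty]$, and tends to infinity with $\max(x,y)$. Hence $I$ has a minimizer. Varying it shows that $\int A(x,y)d\mu(y)$ equals $I(\mu)$ for $\mu$-almost every $x$ and is at least $I(\mu)$ for Lebesgue-almost every $x$. The support is therefore compact. The minimizer is unique, because the logarithmic energy of the image measure under each $s_l$ is strictly convex. Define
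$$U(x)=\int\ln w(x,y)\,d\mu(y),\qquad \tilde V(x)=V(x)-\int h(x,y)\,d\mu(y)+\mbox{const}.$$
With the appropriate constant,
\begin{equation}\label{EL}
U\leq\tilde V\mbox{ on }[0,\infty),\qquad U=\tilde V\mbox{ on the support of }\mu .
\end{equation}
Here the inequality extends from almost every $x$ to every $x$ by averaging over $[x,x+\epsilon]$ and using Fatou's lemma. The equality extends to the whole support by upper semicontinuity of $U$.

The empirical measure $\mu_N=N^{-1}\sum\delta_{x_i}$ lies outside a given weak neighborhood of $\mu$ with a probability exponentially small in $N^2$. To see this, write (\ref{jpd}) as $\exp[-\sum_{i<j}A(x_i,x_j)]$ times a product of the finite measures $x^\alpha e^{-V-V_1}dx$. Jensen's inequality bounds its normalization below by $\exp[-N^2I(\mu)/2-o(N^2)]$; as trial measure one takes $\mu$, cut off near the origin and smoothed. If $I_R$ is the functional with the bounded continuous kernel $\min(A,R)$, then $\sum_{i<j}A(x_i,x_j)\geq N^2I_R(\mu_N)/2-NR/2$. For large $R$ the infimum of $I_R$ outside the neighborhood exceeds $I(\mu)$, since otherwise tightness and monotone convergence would produce a second minimizer.

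We now prove that the limit in (ii) exists. We may assume that $0$ is in the support, since otherwise $c=0$. Then $U(0)=\tilde V(0)$ is finite, and $U(x)-U(0)=\int L(x/t)d\mu(t)$ with $L(s)=\sum_l\beta_l\ln|1-s^{\theta_l}|$. Integration by parts gives
\begin{equation}\label{mellin}
\int_0^\infty L(s)s^{-1-z}ds=\frac{\pi}{z}\chi(z)\qquad(0<\mbox{Re}\,z<\nu).
\end{equation}
This vanishes at $z=\kappa$, and $L$ changes sign exactly once, from negative to positive. Hence
$$q(s)=\int_s^\infty L(x)x^{-1-\kappa}dx>0\qquad\mbox{for all }s>0.$$
Moreover $q(s)=O(s^{\nu-\kappa})$ at $0$ and $q(s)\sim(\gamma/\kappa)s^{-\kappa}\ln s$ at infinity, so $q(s)\geq c_4s^{-\kappa}$ for $s\geq1$. Put $f(y)=y^{-\kappa}\mu[0,y]$. Fubini's theorem applies because $\ln t$ is $\mu$-integrable, and it gives
\begin{equation}\label{T}
T(y)\equiv\int_y^\infty\frac{U(x)-U(0)}{x^{1+\kappa}}dx=\int t^{-\kappa}q(y/t)\,d\mu(t)\geq c_4f(y).
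\end{equation}
Let $B(x)=\sup_{t\geq x}f(t)$. Then
$$\int\max(x,t)^{\tau-\kappa}d\mu(t)=(\kappa-\tau)\int_x^\infty\mu[0,t]\,t^{\tau-\kappa-1}dt\leq C[1+B(x)].$$
By (\ref{holder}), (\ref{hbound}) and (\ref{EL}), it follows that $U(x)-U(0)\leq Cx^{\kappa+\tau}[1+B(x)]$ for $x\leq x_0$. Inserting this in (\ref{T}) gives $B(y)\leq C+C\int_y^{x_0}x^{\tau-1}B(x)dx$ for $y\leq x_0$. So $B$ is bounded, by Gronwall's inequality. The positive part of the first integrand in (\ref{T}) is then integrable down to $0$. Since $T\geq0$, the negative part is integrable too, and $T(0+)$ exists and is finite.

An integration by parts in (\ref{T}) gives
$$T(y)=\int_0^\infty\Gamma(y/t)f(t)\frac{dt}{t},\qquad\Gamma(s)=\kappa q(s)+sq'(s),$$
and $\Gamma$ is integrable against $ds/s$. By (\ref{mellin}), for real $\zeta\neq0$,
$$\int_0^\infty\Gamma(s)s^{-i\zeta}\frac{ds}{s}=-\frac{\pi\chi(\kappa+i\zeta)}{i\zeta}.$$
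This is never zero, because the imaginary part of every cotangent in (\ref{chi}) has the sign of $-\zeta$. At $\zeta=0$ the value is $\pi|\chi'(\kappa)|>0$. Wiener's Tauberian theorem \cite{PW} states that if $f$ is bounded, and its convolution with one integrable kernel of nonvanishing Fourier transform tends to $c$ times the integral of that kernel, then the same holds for every integrable kernel. We apply it in the variable $\ln t$. For each $\lambda>1$, the mean of $f$ over $[y,\lambda y]$ with respect to $dt/t$ then tends, as $y\to0$, to
\begin{equation}\label{cformula}
c=\frac{1}{\pi|\chi'(\kappa)|}\int_0^\infty\frac{U(x)-U(0)}{x^{1+\kappa}}dx .
\end{equation}
On that interval $\lambda^{-\kappa}f(y)\leq f(t)\leq\lambda^\kappa f(\lambda y)$. Letting $\lambda\to1$ proves $f(y)\to c$.

Now let $V$ have its global minimum at $0$. Suppose first that every $s_l$ is a concave function of $x^{\theta_l}$. Then $h(x,y)$ is nonincreasing in $x$, so $\tilde V\geq\tilde V(0)$, and (\ref{EL}) gives $U\geq U(0)$ on the support. Since $U$ decreases strictly to the left of the support, the support contains $0$. In each gap of the support $U$ is a concave function of $\ln x$, because $\phi$ is convex, so $U\geq U(0)$ there also. To the right of the support $U$ increases to infinity. Thus (\ref{cformula}) gives $c>0$. The general case reduces to this one by the change of variable
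$$\hat x=x\exp\int_0^xa(t)\frac{dt}{t},\qquad a(x)=\nu^{-1}\max_l\sup_{t\leq x}|t\rho_l'(t)|=O(x^{\delta_0}).$$
Indeed
$$\frac{ds_l}{d(\hat x^{\theta_l})}=\frac{1}{\theta_l[1+a(x)]}\exp\Big[\rho_l(x)-\theta_l\int_0^xa(t)\frac{dt}{t}\Big]$$
is nonincreasing. It is also positive, continuous, and equal to a constant times $1+O(\hat x^{\delta_0})$, which is all that was used of (\ref{sl}) in deriving (\ref{cformula}). The image of $\mu$ minimizes the transformed functional, and $c$ is unchanged because $\hat x/x\to1$. This proves (ii).

The condition $p>\kappa$ cannot be weakened to $p=\kappa$. Take $s_l=x^{\theta_l}$ and $V=x^\kappa$. The support contains $0$ as above. It has no gaps, since in a gap $\tilde V-U$ would be nonnegative, strictly convex in $\ln x$, and zero at both ends. Hence $U(x)-U(0)=x^\kappa$ near $0$, so $T(y)\to\infty$ and $f$ is unbounded.

It remains to connect the global law with the iteration. Let $c>0$ and $X_j=(cN)^{1/\kappa}x_j$, with $X_j=\infty$ for $j>N$. Fix a small $\epsilon>0$, and then a sufficiently small $\delta>0$. Let $J=\lfloor\delta N\rfloor$, and let $K$ be the power of two in $(\delta^2N/2,\delta^2N]$. Outside an event of probability exponentially small in $N^2$,
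\begin{equation}\label{good}
\max_{K<j\leq J}\Big|\ln\frac{X_j}{\ell_j}\Big|\leq\epsilon,\qquad\sum_{j>J}X_j^{-\nu}\leq CJ^{1-\nu/\kappa},\qquad\sum_{j>J}x_j^{\tau-\kappa}\leq CN,
\end{equation}
with $C$ independent of $\epsilon$ and $\delta$. The first bound follows from $\mu_N\to\mu$ and (ii), since $x_j$ is the $j/N$ quantile of $\mu_N$. It implies $x_J\geq z_0\equiv e^{-1}(\delta/c)^{1/\kappa}$. The other two follow by integrating the bounded continuous functions $\max(x,z_0)^{-\nu}$ and $\max(x,z_0)^{\tau-\kappa}$ against $\mu_N$. Their integrals against $\mu$ are at most $Cz_0^{\kappa-\nu}$ and $C$, because $\mu[0,x]\leq Cx^\kappa$.

Condition on levels $j>K$ which satisfy (\ref{good}). Put $y_j=X_j$ for $K<j\leq J$ and $y_j=\ell_j$ for $j>J$. The conditional law of $X_1,\dots,X_K$ is proportional to $e^{-W_0-W_1}G_K(\cdot|y)$, where
$$W_0=\sum_{i\leq N}[NV(x_i)+V_1(x_i)]-\sum_{i<j\leq N}h(x_i,x_j),$$
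$$W_1=\sum_{i\leq K}\sum_{j>J}\big[\phi(\ln(X_j/X_i))-\phi(\ln(\ell_j/X_i))\big].$$
Moving $x_1,\dots,x_M$ to the origin one at a time, and using (\ref{holder}) and (\ref{hbound}), we see that the oscillation of $W_0$ in these variables is at most
\begin{equation}\label{osc}
CMx_{M+1}^{\kappa+\tau}\Big[N+\sum_{j>M}x_j^{\tau-\kappa}\Big]+CM^2x_{M+1}^{2\tau},
\end{equation}
provided $x_{M+1}\leq x_0$. Put $\sigma=\tau/\kappa$. Let $M\leq K$ and suppose $|\ln(X_j/\ell_j)|\leq1$ for $M<j\leq K$. Then $x_{M+1}\leq C(M/N)^{1/\kappa}\leq x_0$, and the sum in (\ref{osc}) is at most $CN+C\sum_{j\leq N}(j/N)^{\sigma-1}\leq CN$. So (\ref{osc}) is at most $CM^2(M/N)^\sigma$. For small $\delta$ every argument of $\phi$ in $W_1$ exceeds $1$. By (\ref{good}), the terms of $W_1$ with $i\leq M$ therefore sum in absolute value to at most
$$CMX_{M+1}^\nu J^{1-\nu/\kappa}\leq CM^2(M/J)^{\nu/\kappa-1}\leq CM^2(M/J)^\sigma .$$
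Thus $W=W_0+W_1$ satisfies (\ref{omega}) with $\eta=C\delta^\sigma$.

For fixed $n$ we have $\omega_n\to0$ as $N\to\infty$. Averaging (\ref{compare}) over the frozen levels, we find that the L\'evy distance between the law of $(\ln X_1,\dots,\ln X_k)$ and its law under $Q_n$ has upper limit at most $\epsilon+C(n^{-1/4}+\delta^{\sigma/3})$. Letting $\delta\to0$, $\epsilon\to0$ and $n\to\infty$ proves that $(X_1,\dots,X_k)$ converges weakly to $(\xi_1,\dots,\xi_k)$.

To strengthen the convergence, keep $\epsilon$ and $\delta$ small and fixed. By (\ref{rigid}) and (\ref{good}), $\sum_{j>n}X_j^{-\nu}\leq Cn^{1-\nu/\kappa}$ with probability at least $1-Ce^{-n}-o(1)$. So $X\to\xi$ in law for the distance between sequences used above. Given the levels $j>k$, the first $k$ have a law proportional to $e^{-W_0}G_k(\cdot|(X_j)_{j>k})$. In probability $x_{k+1}=O(N^{-1/\kappa})$ and $\sum_{j>k}x_j^{\tau-\kappa}=O(N)$, so the oscillation (\ref{osc}) with $M=k$ tends to zero. The continuity of $G_k$ in total variation, with Skorokhod's representation, now gives convergence of $(X_1,\dots,X_k)$ in total variation. The same then holds for the configuration of points in $[0,S]$. The number of these points is at most $N$. By (\ref{rigid}), it exceeds a large power of two $n\leq K$ with probability at most $Ce^{-n}$ plus a term exponentially small in $N^2$. All its moments are therefore bounded. The $L^1$ distance between two $k$-point functions on $[0,S]^k$ is the supremum, over $|g|\leq1$ supported there, of the difference of the means of $\sum g(X_{i_1},\dots,X_{i_k})$, summed over distinct indices. By the Cauchy--Schwarz inequality this tends to zero, and (iii) is proved.

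Since the limit depends only on the exponents, one solvable model determines it for a whole class. Take $m=2$, $\beta_1=\beta_2=1$, $\theta_1=1$ and $\theta_2=\theta$, so that $\kappa=\theta/(1+\theta)$. For pure powers, $V=x$ and $V_1=0$, Borodin \cite{Borodin} proved that the correlation functions of $N^{1/\kappa}x_j$ converge to determinants of the kernel
\begin{equation}\label{kernel}
\theta x^\alpha\int_0^1J_{\frac{\alpha+1}{\theta},\frac1\theta}(xt)\,J_{\alpha+1,\theta}((yt)^\theta)\,t^\alpha dt,\qquad J_{a,b}(x)=\sum_{j\geq0}\frac{(-x)^j}{j!\,\Gamma(a+bj)},
\end{equation}
where $\Gamma$ now denotes Euler's function. The known density of this model \cite{FW} gives $c=c_0\equiv\pi^{-1}(1+\theta)\theta^{-\kappa}\sin[\pi/(1+\theta)]$. By (iii), the kernel (\ref{kernel}) describes the limit of $(cN/c_0)^{1/\kappa}x_j$ in every model (\ref{jpd}) with these exponents and $c>0$, whether or not its biorthogonal polynomials are known. Other values of $\theta_1$ reduce to this case in the variable $x^{\theta_1}$. In the same way, when all $\theta_l=1$ we have $\kappa=1/2$, and $\xi$ is a constant multiple of the hard edge limit of the $\beta$-Laguerre ensemble \cite{RR}.

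For polynomials $r$ and $s$, the class is thus fixed by their lowest nonconstant powers and not by their degrees. For the metallic wire, in the variable for which the transmission eigenvalue is $1/\cosh^2\sqrt x$, one has $s_1=x$, $s_2=\sinh^2\sqrt x$, $\beta_1=\beta_2=\beta/2$ and an increasing linear potential \cite{BR,Caselle}. Both $\theta_l$ equal $1$, and $c>0$ by (ii). This interaction therefore gives the standard hard edge statistics for every $\beta$, as was indicated for $\beta=2$ in \cite{WY}. Replacing it by a monomial $x^k$ with $k>1$ leads to a different class.

In summary, we have constructed the hard edge limit of random matrix models with additional two-body interactions for arbitrary positive exponents. We have shown that it governs every model (\ref{jpd}) with $c>0$, and in particular every one whose potential is smallest at the origin. The method does not give the pointwise asymptotics of kernels and polynomials that Riemann--Hilbert analysis provides where it applies. It also does not treat $c=0$, which includes the transition to a soft edge.

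\end{document}
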